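\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\T{\mathbb T}
\newcommand\D{\mathbb D}
\newcommand\EE{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\ID{\mathbb I}
\newcommand\one{\mathbf 1}
\newcommand\PW{\mathrm{PW}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\RE}{Re}

\title{Eigenvalue majorization for the sine kernel\\ on sets of given measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Among all subsets of the line with a given measure, intervals are the unique
maximizers of the sum of the $k$ largest eigenvalues of the sine kernel, for
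every $k$. This solves the extremal problem of Donoho and Stark for the whole
spectrum. It also shows that an interval is the set least likely to be a gap
for the sine process. The same inequalities hold for the circular unitary
ensemble of any size. The proof folds the set onto an interval while keeping
the Christoffel--Darboux form of the kernel, and then reduces the resulting
matrix kernel to a scalar one by a determinant identity.
\end{abstract}

\section{Introduction}

Let $N_E$ be the number of points of the sine process in a measurable set
$E\subset\R$ with $0<|E|<\infty$. This process, the bulk limit of the unitary
ensembles, is determinantal with kernel $\sin\pi(x-y)/\pi(x-y)$. After a
conjugation by $e^{\pi ix}$, which changes no probability and no eigenvalue,
the kernel reads
\begin{equation}\label{K}
 K(x,y)=\int_0^1e^{2\pi i\xi(x-y)}\,d\xi=\frac{e^{2\pi i(x-y)}-1}{2\pi i(x-y)} .
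\end{equation}
As an operator, $K$ is the orthogonal projection of $L^2(\R)$ onto the
Paley--Wiener space $\PW$ of functions with frequencies in $[0,1]$. The
restriction $K_E=\one_EK\one_E$ has trace $|E|$, and its nonzero eigenvalues
\[
 1>\lambda_1(E)\ge\lambda_2(E)\ge\cdots>0
\]
are the eigenvalues of $K\one_EK$ on $\PW$. By Ky Fan's principle,
\begin{equation}\label{Fan}
 \Lambda_k(E)\equiv\sum_{j=1}^k\lambda_j(E)
 =\max\Bigl\{\sum_{j=1}^k\int_E|f_j|^2:\ f_1,\dots,f_k\in\PW
 \mbox{ orthonormal}\Bigr\}.
\end{equation}

These eigenvalues determine the law of $N_E$, which is that of a sum of
independent Bernoulli variables with means $\lambda_j(E)$ \cite{HKPV}. In
particular, the gap probability and the kernel of the Janossy densities on $E$
are
\begin{equation}\label{gap}
 \PP(N_E=0)=\det(\ID-K_E),\qquad L_E=K_E(\ID-K_E)^{-1}.
\end{equation}

Which set of a given measure is extremal for these quantities? Donoho and Stark
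\cite{DS89} conjectured in 1989 that $\lambda_1(E)$ is largest for an interval.
They proved this for $|E|\le0.8$ in \cite{DS93}, and a proof for all $|E|$ has
recently been announced by Abreu and Speckbacher \cite{AS26}. The top eigenvalue
does not control (\ref{gap}), and as far as we know the extremal problem for the
rest of the spectrum has remained open. We settle it here.

\begin{theorem}\label{main}
Let $E\subset\R$ be measurable with $0<|E|<\infty$, and let $J$ be an interval
with $|J|=|E|$. Then, for every $k\ge1$,
\begin{equation}\label{mainineq}
 \lambda_1(E)+\cdots+\lambda_k(E)\le\lambda_1(J)+\cdots+\lambda_k(J).
\end{equation}
If equality holds for some $k$, then $E$ is an interval up to a null set.
\end{theorem}

By scaling and modulation, the same is true for any interval of frequencies.

Our use of restricted weights in Section \ref{sec:op} follows the treatment of
Janossy densities by Rider and Zhou
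\cite{RZ}. That treatment rests on an observation of Borodin and Soshnikov \cite{BS03}: for
an orthogonal polynomial ensemble, $L_E$ is the Christoffel--Darboux kernel of
the weight cut down to the complement of $E$. A question about a set thus
becomes a question about a fixed space of polynomials under a restricted weight.
The proof of Theorem \ref{main} also works with a kernel of Christoffel--Darboux
form, and passes from $E$ to the interval by exact transformations.

The restricted polynomials appear explicitly in the circular unitary ensemble
$\mathrm{CUE}_n$. Let $\sigma$ be normalized arc length on the boundary $\T$ of
the unit disk $\D$. For real $f\in L^1(\T)$, introduce the Toeplitz matrix and
the Herglotz integral
\[
 T_n(f)=\bigl[\hat f(j-k)\bigr]_{j,k=0}^{n-1},\qquad
 H_f(z)=\int_\T\frac{w+z}{w-z}f(w)\,d\sigma(w)
       =\hat f(0)+2\sum_{m\ge1}\hat f(m)z^m .
\]
The $\mathrm{CUE}_n$ kernel restricted to $E\subset\T$ has the same nonzero
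eigenvalues as $T_n(\one_E)$, and
\begin{equation}\label{hd}
 \PP_n(N_E=0)=\det T_n(1-\one_E)=\prod_{d=0}^{n-1}h_d(E),\qquad
 h_d(E)=\min_{p=z^d+\cdots}\int_{\T\setminus E}|p|^2\,d\sigma .
\end{equation}
For Hermitian matrices of equal size, write $X\prec Y$ if $\tr X=\tr Y$ and, for
each $k$, the sum of the $k$ largest eigenvalues of $X$ is at most that of $Y$.

\begin{theorem}\label{circle}
Let $f,g\in L^1(\T)$ be real. Suppose that $H_g=H_f\circ\theta$ for an analytic
$\theta:\D\to\D$ with $\theta(0)=0$. Then $T_n(g)\prec T_n(f)$ for all $n$.

If $0<\sigma(E)<1$ and $J$ is an arc with $\sigma(J)=\sigma(E)$, then for all
$n$ and $d$,
\begin{equation}\label{circleineq}
 T_n(\one_E)\prec T_n(\one_J)\qquad\mbox{and}\qquad h_d(E)\ge h_d(J).
\end{equation}
The ratio $\PP_n(N_E=0)/\PP_n(N_J=0)$ is nondecreasing in $n$, and it exceeds $1$
for $n\ge2$ unless $E$ is an arc up to a null set.
\end{theorem}

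The first assertion is a version of Littlewood's subordination principle for
finite sections. It comes from a statement about arbitrary contractions. For a
finite Blaschke product $B$, let $S_B$ be the compression of multiplication by
$w$ to $\mathcal H_B=H^2\ominus BH^2$.

\begin{theorem}\label{contraction}
Let $A$ be an $n\times n$ matrix with $\|A\|\le1$ and eigenvalues
$z_1,\dots,z_n\in\D$, and set $B(w)=\prod_j(w-z_j)/(1-\bar z_jw)$. There are
finitely many linear maps $V_\iota:\C^n\to\mathcal H_B$ with
\begin{equation}\label{Kraus}
 \sum_\iota V_\iota V_\iota^*=\ID,\qquad
 \sum_\iota V_\iota^*S_B^mV_\iota=A^m\quad(m=0,1,2,\dots).
\end{equation}
Consequently, for all $F,G$ analytic in $\D$ and every unitarily invariant norm,
the norm of $F(A)+G(A)^*$ is at most that of $F(S_B)+G(S_B)^*$.
\end{theorem}

We first draw the probabilistic consequences of Theorem \ref{main}. Section
\ref{sec:first} then constructs a map that folds $E$ onto $J$, and uses it to
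compare the restricted polynomials. Section \ref{sec:trans} carries the kernel
$K$ through two transformations, and (\ref{mainineq}) follows in Section
\ref{sec:proof}. Theorems \ref{circle} and \ref{contraction} are proved in
Section \ref{sec:circle}. The multipliers needed for the second transformation
are built in Section \ref{sec:exist}, and Section \ref{sec:equal} treats the case
of equality.

\medskip
\noindent{\bf Remark.} The closest earlier work is \cite{AS26}, which we cite
from memory and do not use. It concerns $k=1$, on the circle and on the line, and
we claim no credit for the inequality in that case. The sum of the squared
eigenvalues in Theorem \ref{circle} is covered by Rogosinski's coefficient
inequality \cite{Ro}. Gap probabilities for a fixed union of intervals were known
asymptotically under dilation \cite{DIZ}. As $d\to\infty$, the second inequality
in (\ref{circleineq}) corresponds to Beurling's theorem that arcs have the least
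capacity for their length \cite{Ah}.

For the operator norm, Theorem \ref{contraction} is classical; see \cite{PY}, and
\cite{HH} for nilpotent $A$. That case needs only the second relation in
(\ref{Kraus}). The new point is that the first can be had at the same time. The
folding map is the one behind the lemmas of Boole and of Stein and Weiss
\cite{SW}, and the orthogonal bases in its fibers are those of Clark \cite{Cl}.
Completely positive maps were used to prove majorization for coherent states in
\cite{LS,DP}. Our method needs the frequencies to fill an interval, and we prove
nothing when both sets are arbitrary.

\subsection{Gap probabilities and counting statistics}

\begin{cor}\label{cor1}
Let $E$ and $J$ be as in Theorem \ref{main}, with $E$ not an interval up to a
null set.
\begin{itemize}
\item[(a)] If $\varphi$ is continuous and convex on $[0,1)$ with $\varphi(0)=0$,
then $\sum_j\varphi(\lambda_j(E))\le\sum_j\varphi(\lambda_j(J))$. The inequality
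is strict if $\varphi$ is strictly convex and the right side is finite.
\item[(b)] $\PP(N_E=0)>\PP(N_J=0)$, and $\tr L_E^p<\tr L_J^p$ for all $p\ge1$.
\item[(c)] $\EE\,\psi(N_E)\ge\EE\,\psi(N_J)$ for every convex $\psi:\R\to\R$.
\end{itemize}
\end{cor}

By (a), intervals are the only maximizers of the Schatten norms of $K_E$ of order
$p>1$. They are also the only minimizers of
$-\sum_j[\lambda_j\log\lambda_j+(1-\lambda_j)\log(1-\lambda_j)]$, the entanglement
entropy of $E$ in the free Fermi gas. Combining (b) with the asymptotics for one
interval \cite{Kr,Eh} gives
\[
 \min_{|E|=s}\log\PP(N_E=0)=-\frac{\pi^2s^2}{8}-\frac14\log\frac{\pi s}{2}
 +\frac{\log2}{12}+3\zeta'(-1)+o(1),\qquad s\to\infty .
\]

One may also fix the interval and vary the process. Repulsion in stationary
determinantal processes is compared in \cite{BL} through the pair correlation.
On the line we obtain a comparison of the whole counting distribution.

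\begin{cor}\label{cor2}
Let $0\le g\le1$ with $\int_\R g=1$. Let $N^g_J$ be the number of points in a
bounded interval $J$ of the determinantal process with kernel
$\int g(\xi)e^{2\pi i\xi(x-y)}d\xi$. Then $\EE\,\psi(N^g_J)\ge\EE\,\psi(N_J)$ for
every convex $\psi$. In particular, among these processes the sine process has
the smallest gap probability and the smallest number variance on every interval.
\end{cor}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
Set $b=\lambda_1(J)$. For $t>0$ we have
$\sum_j(\lambda_j-t)_+=\max_{k\ge0}(\Lambda_k-kt)$. Since the traces agree,
Theorem \ref{main} gives
\[
 \sum_j\min(\lambda_j(E),t)>\sum_j\min(\lambda_j(J),t),\qquad0<t<b .
\]
On $[0,b]$ we can write
$\varphi(x)=x\varphi'(b-)-\int_{(0,b)}\min(x,t)\,\varphi''(dt)$, and (a) follows.
For (b), take $\varphi(x)=-\log(1-x)$ and $\varphi(x)=(x/(1-x))^p$.

Part (c) uses Hoeffding's argument \cite{Ho}. For a finite sum $N$ of independent
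Bernoulli variables with means $p_j$, fix $p_1+p_2$ and the other means. Then
$\EE\psi(N)$ is affine in $p_1p_2$, and its slope is the mean of a second
difference of $\psi$, which is nonnegative. Hence $\EE\psi(N)$ is Schur concave
in $(p_j)$. The vector $(\lambda_1(E),\dots,\lambda_m(E))$ is majorized by the
vector whose partial sums are $\min(\Lambda_k(J),\Lambda_m(E))$, $k\le m$. As
$m\to\infty$ these two vectors converge in $\ell^1$ to $\lambda(E)$ and
$\lambda(J)$. Since $\EE(N-t)_+$ is Lipschitz for the $\ell^1$ norm, (c) holds for
$\psi(x)=(x-t)_+$. On the nonnegative integers, every convex function is an
affine function plus a nonnegative combination of these. Monotone convergence
finishes the proof of (c).

For Corollary \ref{cor2}, take $J=(0,s)$. By Fourier transform and scaling, the
restricted kernel is unitarily equivalent to $Kg_sK$ on $\PW$, where
$g_s(x)=g(-x/s)$ has integral $s$. Given orthonormal $f_1,\dots,f_k\in\PW$, let
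$\rho=\sum|f_j|^2$, and let $E$ be a superlevel set of $\rho$ of measure $s$.
Then $\int g_s\rho\le\int_E\rho\le\Lambda_k(J)$. The eigenvalues of $Kg_sK$
therefore satisfy (\ref{mainineq}) and sum to $s$, so the proof of (c) applies.
\end{proof}

\section{Restricted weights and a first comparison}\label{sec:first}

On the circle and on the line, the folding map is obtained from the Cauchy
transform of $\one_E$.

\subsection{The folding map}

\subsubsection{The circle}

Let $E$ and $J$ be as in Theorem \ref{circle}. The real part of $H_{\one_E}$ is
the harmonic measure of $E$, so $H_{\one_E}$ maps $\D$ into the strip
$0<\RE\zeta<1$. For the arc, $H_{\one_J}$ is an affine function of the logarithm
of a M\"obius map, and it is a conformal map onto this strip. Both functions
equal $\sigma(E)$ at the origin. Hence
\begin{equation}\label{thetacircle}
 \theta=H_{\one_J}^{-1}\circ H_{\one_E}
\end{equation}
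is an analytic self-map of $\D$ with $\theta(0)=0$ and
$H_{\one_E}=H_{\one_J}\circ\theta$.

\subsubsection{The line}

Here we take
\begin{equation}\label{E}
 E=\bigcup_{j=1}^r(a_j,b_j),\qquad a_1<b_1<a_2<\cdots<b_r,\qquad
 \ell=|E|,\qquad J=(0,\ell).
\end{equation}
Set $p(z)=\prod_j(z-a_j)$ and $q(z)=\prod_j(z-b_j)$, and define
\begin{equation}\label{theta}
 \theta(z)=\frac{\ell}{1-q(z)/p(z)} .
\end{equation}

\begin{lemma}\label{fold}
There are $c_0\in\R$, points $c_1<\cdots<c_{r-1}$ and weights $\mu_j>0$ such that
\begin{equation}\label{partial}
 \theta(z)=z-c_0-\sum_{j=1}^{r-1}\frac{\mu_j}{z-c_j}.
\end{equation}
For real $w$, the equation $\theta(x)=w$ has $r$ distinct real solutions, and
their sum is $w+\sum_ja_j$. Finally, $\theta^{-1}(J)=E$.
\end{lemma}

\begin{proof}
In the upper half-plane $q(z)/p(z)=\exp\int_E(x-z)^{-1}dx$, and the exponent has
imaginary part in $(0,\pi)$. So $q/p$ maps the upper half-plane into itself, and
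then so does $\theta$. Also, $\theta$ is a real rational function of degree $r$.
Since $p-q=\ell z^{r-1}+\cdots$, it satisfies $\theta(z)=z+O(1)$ at infinity.
These facts give (\ref{partial}).

By (\ref{partial}), $\theta$ increases from $-\infty$ to $\infty$ on each of the
$r$ intervals into which its poles cut $\R$. The solutions of $\theta(x)=w$ are
the roots of the monic polynomial $(1-w/\ell)p+(w/\ell)q$, from which their sum
is read off. Last, $0<\theta(x)<\ell$ exactly when $q(x)/p(x)<0$, that is, when
$x\in E$.
\end{proof}

For instance, if $E=(-b,-a)\cup(a,b)$, then $\theta(z)=z+b-a-ab/z$.

\subsection{The restricted orthogonal polynomials}\label{sec:op}

Let $A$ be a contraction on $\C^n$ with spectrum in $\D$. Its functional model
\cite{SNF} is the map
\begin{equation}\label{WA}
 (W_Ah)(w)=D(\ID-wA^*)^{-1}h,\qquad D=(\ID-AA^*)^{1/2},\qquad h\in\C^n .
\end{equation}
Expanding in powers of $w$ and using $\sum_{j\ge0}A^jD^2A^{*j}=\ID$, we find
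\begin{equation}\label{moments}
 \int_\T w^m\langle W_Ah,W_Ah'\rangle\,d\sigma=\langle A^mh,h'\rangle,
 \qquad m\ge0 .
\end{equation}
It follows that $\int f|W_Ah|^2d\sigma=\RE\langle H_f(A)h,h\rangle$ for real
$f\in L^1(\T)$.

Now identify $\C^n$ with the polynomials of degree less than $n$, and let $S$ be
multiplication by $z$ modulo $z^n$. Then $T_n(f)=\RE H_f(S)$, where
$\RE X=(X+X^*)/2$. Suppose that $H_g=H_f\circ\theta$ as in Theorem \ref{circle}.
The matrix $A=\theta(S)$ is a compression of multiplication by $\theta$ on $H^2$,
so it is a contraction. It is nilpotent because $\theta(0)=0$. Moreover,
\begin{equation}\label{Tg}
 T_n(g)=\RE H_f(A).
\end{equation}

\begin{proposition}\label{op}
With $E$ and $J$ as in Theorem \ref{circle}, $h_d(E)\ge h_d(J)$ for all $d\ge0$.
For $d=1$ the inequality is strict unless $E$ is an arc up to a null set.
\end{proposition}

\begin{proof}
By reversing coefficients, $h_d(E)$ is also the minimum of
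$\int_{\T\setminus E}|p|^2d\sigma$ over polynomials of degree at most $d$ with
$p(0)=1$. In other words, $1/h_d(E)$ is the Christoffel--Darboux kernel of the
restricted weight at the origin.

Take $n=d+1$ and $A=\theta(S)$, with $\theta$ from (\ref{thetacircle}). Since $A$
is nilpotent, $\tilde p(w)=\langle(W_Ap)(w),1\rangle$ is a polynomial of degree at
most $d$. Since $A^*1=0$, we have $D1=1$, and so $\tilde p(0)=p(0)$. By
(\ref{moments}) and (\ref{Tg}),
\[
 \int_{\T\setminus E}|p|^2\,d\sigma=\int_{\T\setminus J}|W_Ap|^2\,d\sigma
 \ge\int_{\T\setminus J}|\tilde p|^2\,d\sigma\ge h_d(J).
\]
Next, $h_1(E)=1-\sigma(E)-|\widehat{\one_E}(1)|^2/(1-\sigma(E))$, and
$\widehat{\one_E}(1)=\theta'(0)\,\widehat{\one_J}(1)$ with
$\widehat{\one_J}(1)\ne0$. By Schwarz's lemma $|\theta'(0)|<1$, unless $\theta$ is
a rotation. In that case $E$ is an arc.
\end{proof}

So folding trades the set $E$ for $J$, at the price of making the functions vector
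valued. For a single function one can pass to scalar components, as above. For
several functions this loses their orthogonality. To keep track of it we must
transform the whole reproducing kernel.

\section{Transformations of the kernel}\label{sec:trans}

We return to the line, with $E$, $J$ and $\theta$ as in (\ref{E}) and
(\ref{theta}).

\subsection{First transformation $K\mapsto\mathbf K$}

Introduce the column vector
\[
 v(x)=\Bigl(1,\frac{\sqrt{\mu_1}}{x-c_1},\dots,
 \frac{\sqrt{\mu_{r-1}}}{x-c_{r-1}}\Bigr)^T .
\]
By (\ref{partial}),
\begin{equation}\label{vv}
 v(x)^Tv(y)=\frac{\theta(x)-\theta(y)}{x-y},\qquad v(x)^Tv(x)=\theta'(x)\ge1 .
\end{equation}
Thus, for real $w$, the $r$ vectors $v(x)$ with $\theta(x)=w$ form an orthogonal
basis of $\C^r$:
\begin{equation}\label{complete}
 \sum_{\theta(x)=w}\frac{v(x)v(x)^T}{\theta'(x)}=\ID .
\end{equation}
For $f\in\PW$ and real $w$, define
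\begin{equation}\label{W}
 (Wf)(w)=\sum_{\theta(x)=w}f(x)\frac{v(x)}{\theta'(x)},\qquad
 \Theta(w)=\sum_{\theta(x)=w}e^{2\pi ix}\,\frac{v(x)v(x)^T}{\theta'(x)} .
\end{equation}
Fix an orthonormal basis $(\phi_m)$ of $\PW$, and set
$\mathbf K(w,w')=\sum_m(W\phi_m)(w)\,(W\phi_m)(w')^*$.

\begin{lemma}\label{first}
For every Borel set $Y\subset\R$ and every $f\in\PW$,
\begin{equation}\label{push}
 \int_Y|Wf|^2\,dw=\int_{\theta^{-1}(Y)}|f|^2\,dx .
\end{equation}
The matrices $\Theta(w)$ are unitary, and for real $w\ne w'$,
\begin{equation}\label{CD}
 \mathbf K(w,w')=\frac{\Theta(w)\Theta(w')^*-\ID}{2\pi i(w-w')},\qquad
 \det\Theta(w)\,\overline{\det\Theta(w')}=e^{2\pi i(w-w')} .
\end{equation}
\end{lemma}

\begin{proof}
Orthogonality gives $|Wf(w)|^2=\sum_{\theta(x)=w}|f(x)|^2/\theta'(x)$. A change of
variables on each branch of $\theta$ then yields (\ref{push}). The matrix
$\Theta(w)$ has orthogonal eigenvectors $v(x)$ with eigenvalues $e^{2\pi ix}$. It
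is therefore unitary, and Lemma \ref{fold} gives its determinant.

In the next display, sums run over $\theta(x)=w$ and $\theta(y)=w'$. By (\ref{vv})
and (\ref{complete}),
\begin{align*}
 \Theta(w)\Theta(w')^*-\ID
 &=\sum_{x,y}\bigl(e^{2\pi i(x-y)}-1\bigr)\,\frac{w-w'}{x-y}\,
   \frac{v(x)v(y)^T}{\theta'(x)\theta'(y)}\\
 &=2\pi i(w-w')\sum_{x,y}K(x,y)\,\frac{v(x)v(y)^T}{\theta'(x)\theta'(y)} .
\end{align*}
The last sum is $\mathbf K(w,w')$, because
$K(x,y)=\sum_m\phi_m(x)\overline{\phi_m(y)}$.
\end{proof}

\subsection{Second transformation $\mathbf K\mapsto K$}

The folded kernel is again of Christoffel--Darboux form. By (\ref{CD}), replacing
$\Theta$ by its determinant would return us to the sine kernel. The next lemma
achieves this replacement by multiplications that preserve the pointwise norm.

\begin{lemma}\label{mult}
For each $r\ge1$ there is a finite family of row vectors $u_\iota(\Theta)$ of
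length $r$, whose entries are polynomials in the entries of an $r\times r$ matrix
$\Theta$, with the following properties.
\begin{itemize}
\item[(a)] If $\Theta$ is unitary, then
$\sum_\iota u_\iota(\Theta)^*u_\iota(\Theta)=\ID$.
\item[(b)] For all $\Theta$ and $\widetilde\Theta$,
\[
 \sum_\iota u_\iota(\Theta)\,\bigl(\Theta\widetilde\Theta^*-\ID\bigr)\,
 u_\iota(\widetilde\Theta)^*=\det\Theta\;\overline{\det\widetilde\Theta}-1 .
\]
\item[(c)] The family contains each of the $r$ coordinate rows, multiplied by
$\pm r^{-1/2}$.
\end{itemize}
\end{lemma}

The proof is in Section \ref{sec:exist}. Assuming the lemma, define
\begin{equation}\label{V}
 (V_\iota f)(w)=u_\iota(\Theta(w))\,(Wf)(w),\qquad f\in\PW .
\end{equation}

\begin{proposition}\label{channel}
The operators $V_\iota:\PW\to L^2(\R)$ are bounded, and
\begin{equation}\label{three}
 \sum_\iota\|V_\iota f\|^2=\|f\|^2,\qquad
 \sum_\iota\int_J|V_\iota f|^2=\int_E|f|^2,\qquad
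 \sum_\iota V_\iota V_\iota^*=K .
\end{equation}
In particular, each $V_\iota$ maps $\PW$ into itself.
\end{proposition}

\begin{proof}
By Lemma \ref{mult}(a), $\sum_\iota|V_\iota f|^2=|Wf|^2$ pointwise. The first two
identities are then (\ref{push}) with $Y=\R$ and $Y=J$. By Lemma \ref{mult}(b)
and (\ref{CD}), for $w\ne w'$,
\[
 \sum_{\iota,m}(V_\iota\phi_m)(w)\overline{(V_\iota\phi_m)(w')}
 =\sum_\iota u_\iota(\Theta(w))\,\mathbf K(w,w')\,u_\iota(\Theta(w'))^*
 =K(w,w').
\]
Also
$\sum_{\iota,m}|V_\iota\phi_m(w)|^2=\sum_{\theta(x)=w}1/\theta'(x)\le r$. For
$g\in L^1\cap L^2$ we may therefore integrate term by term against
$\overline{g(w)}g(w')$, which gives
$\sum_\iota\|V_\iota^*g\|^2=\langle Kg,g\rangle$. The third identity follows by
density. It implies that $V_\iota^*g=0$ whenever $g\perp\PW$, which is the last
claim.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

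We prove (\ref{mainineq}) here, and leave the case of equality to Section
\ref{sec:equal}. First let $E$ have the form (\ref{E}). Let $P$ be the orthogonal
projection onto the span of a maximizing system in (\ref{Fan}), and set
\begin{equation}\label{Gamma}
 \Gamma=\sum_\iota V_\iota PV_\iota^* .
\end{equation}
The three identities in (\ref{three}) give, in order,
\[
 \tr\Gamma=k,\qquad\tr(\one_J\Gamma)=\Lambda_k(E),\qquad0\le\Gamma\le K .
\]
Let $(\psi_j)$ be an orthonormal basis of $\PW$ with
$K\one_J\psi_j=\lambda_j(J)\psi_j$, and put
$\gamma_j=\langle\Gamma\psi_j,\psi_j\rangle$. Then $0\le\gamma_j\le1$,
$\sum_j\gamma_j=k$ and $\Lambda_k(E)=\sum_j\lambda_j(J)\gamma_j$. For any
$\tau\in[\lambda_{k+1}(J),\lambda_k(J)]$ it follows that
\begin{equation}\label{deficit}
 \Lambda_k(J)-\Lambda_k(E)=\sum_{j\le k}(\lambda_j(J)-\tau)(1-\gamma_j)
 +\sum_{j>k}(\tau-\lambda_j(J))\,\gamma_j\ \ge\ 0 .
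\end{equation}

For general $E$, note that every orthonormal system in $\PW$ satisfies
$\sum_j|f_j(x)|^2\le K(x,x)=1$. Hence (\ref{Fan}) gives
$|\Lambda_k(E)-\Lambda_k(E')|\le|E\triangle E'|$. Every set of finite measure can
be approximated in this sense by sets of the form (\ref{E}), and both sides of
(\ref{mainineq}) pass to the limit. \qed

\section{Proofs of Theorems \ref{circle} and \ref{contraction}}\label{sec:circle}

\begin{proof}[Proof of Theorem \ref{contraction}]
The map $W_A$ of (\ref{WA}) plays the part of the first transformation. Set
$\widetilde D=(\ID-A^*A)^{1/2}$, so that $A\widetilde D=DA$. The characteristic
function of $A$ is the $n\times n$ matrix
\[
 \Theta(w)=-A+wD(\ID-wA^*)^{-1}\widetilde D .
\]
It satisfies the standard identities \cite[Ch.~VI]{SNF}
\begin{align}
 \ID-\Theta(w)\Theta(w')^*
 &=(1-w\bar w')\,D(\ID-wA^*)^{-1}(\ID-\bar w'A)^{-1}D,\label{char1}\\
 \Theta(w)\widetilde D&=D(\ID-wA^*)^{-1}(w-A),\label{char2}
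\end{align}
which can be checked by multiplying out. By (\ref{char1}), $\Theta$ is unitary on
$\T$, and the operator $W_AW_A^*$ on $L^2(\T;\C^n)$ has kernel
$(\ID-\Theta(w)\Theta(w')^*)/(1-w\bar w')$.

If $\|A\|<1$, then $\det D=\det\widetilde D\ne0$, and (\ref{char2}) gives
\[
 \det\Theta(w)=\frac{\det(w-A)}{\det(\ID-wA^*)}=B(w).
\]
If $\|A\|=1$, the same formula follows by applying it to $sA$ and letting
$s\uparrow1$.

Now apply Lemma \ref{mult} with $r=n$, and define $V_\iota:\C^n\to L^2(\T)$ by
$(V_\iota h)(w)=u_\iota(\Theta(w))(W_Ah)(w)$. By part (b), the operator
$\sum_\iota V_\iota V_\iota^*$ has kernel
\[
 \frac{1-B(w)\overline{B(w')}}{1-w\bar w'},
\]
so it is the orthogonal projection onto $\mathcal H_B$. Hence each $V_\iota$ maps
into $\mathcal H_B$, and the first relation in (\ref{Kraus}) holds. The
compression of multiplication by $w^m$ to $\mathcal H_B$ is $S_B^m$. Part (a) and
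(\ref{moments}) therefore give
\[
 \sum_\iota\langle S_B^mV_\iota h,V_\iota h'\rangle
 =\int_\T w^m\langle W_Ah,W_Ah'\rangle\,d\sigma=\langle A^mh,h'\rangle ,
\]
which is the second relation.

The map $\Phi(X)=\sum_\iota V_\iota^*XV_\iota$ sends $F(S_B)+G(S_B)^*$ to
$F(A)+G(A)^*$. Both $\Phi$ and its adjoint are completely positive and unital, so
$\Phi$ is a contraction in the operator norm and in the trace norm. The sum of the
$k$ largest singular values of $X$ equals $\min\{\|Y\|_1+k\|Z\|:X=Y+Z\}$, so $\Phi$
does not increase it. By Fan's dominance theorem, $\Phi$ increases no unitarily
invariant norm. Both facts are in \cite[Section IV.2]{Bh}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{circle}]
Apply Theorem \ref{contraction} to the nilpotent contraction $A=\theta(S)$ of
Section \ref{sec:op}. Here $B(w)=w^n$ and $S_B=S$, so (\ref{Tg}) becomes
\[
 T_n(g)=\sum_\iota V_\iota^*\,T_n(f)\,V_\iota,\qquad
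 \sum_\iota V_\iota^*V_\iota=\sum_\iota V_\iota V_\iota^*=\ID .
\]
The traces agree, and the argument from (\ref{Gamma}) to (\ref{deficit}) gives
$T_n(g)\prec T_n(f)$. By (\ref{thetacircle}) this applies to $g=\one_E$ and
$f=\one_J$. The remaining assertions follow from Proposition \ref{op} and
(\ref{hd}).
\end{proof}

\section{Existence of the multipliers}\label{sec:exist}

\begin{proof}[Example $(r=2)$]
Let $e_1,e_2$ be the standard basis. Take the four linear forms
\[
 \xi\mapsto2^{-1/2}\det[\xi,e_j],\qquad
 \xi\mapsto2^{-1/2}\det[\xi,\Theta e_j],\qquad j=1,2 .
\]
If $\Theta$ is unitary, each pair contributes $|\xi|^2/2$ to the sum of squares,
which is (a). Put $Y=\Theta\widetilde\Theta^*$. In (b), the first pair contributes
$\frac12\tr(Y-\ID)$. The second contributes
$\frac12\tr\bigl((Y-\ID)\adj Y\bigr)=\det Y-\frac12\tr Y$. The total is $\det Y-1$.
\renewcommand{\qedsymbol}{}
\end{proof}

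For larger $r$, the columns of $\ID$ and of $\Theta$ have to be mixed.

\begin{proof}[Proof of Lemma \ref{mult}]
The index $\iota=(\alpha,\beta)$ runs over the pairs of subsets of
$\{1,\dots,r\}$, not necessarily disjoint, with $|\alpha|+|\beta|=r-1$. Write
$X_\alpha$ for the columns of a matrix $X$ indexed by $\alpha$. Define the row
$u_\iota(\Theta)$ by
\begin{equation}\label{u}
 u_\iota(\Theta)\,\xi=\Bigl(\frac{|\alpha|!\,|\beta|!}{r!}\Bigr)^{1/2}
 \det\bigl[\,\xi,\ \ID_\alpha,\ \Theta_\beta\,\bigr],\qquad\xi\in\C^r .
\end{equation}
The choices with $\beta=\emptyset$ give (c).

For $0\le t\le1$, set $M_t=(1-t)\ID+t\,\Theta\widetilde\Theta^*$. For
$\xi,\eta\in\C^r$ we have a factorization through two $r\times(2r+1)$ matrices,
\[
 M_t+\varepsilon\,\xi\eta^*
 =\bigl[\,\varepsilon\xi,\ (1-t)\ID,\ t\Theta\,\bigr]\,
  \bigl[\,\eta,\ \ID,\ \widetilde\Theta\,\bigr]^* .
\]
Take determinants, expand the right side by the Cauchy--Binet formula, and compare
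the coefficients of $\varepsilon$. Only minors containing the first column
contribute, and so
\[
 \eta^*(\adj M_t)\,\xi=\s\sum_{\alpha,\beta}(1-t)^{|\alpha|}t^{|\beta|}\,
 \det[\xi,\ID_\alpha,\Theta_\beta]\;
 \overline{\det[\eta,\ID_\alpha,\widetilde\Theta_\beta]} .
\]
Since $\int_0^1(1-t)^{|\alpha|}t^{|\beta|}dt=|\alpha|!\,|\beta|!/r!$, integration
gives
\begin{equation}\label{adj}
 \sum_\iota u_\iota(\widetilde\Theta)^*u_\iota(\Theta)=\int_0^1\adj M_t\,dt .
\end{equation}

If $\widetilde\Theta=\Theta$ is unitary, then $M_t=\ID$ for all $t$, which proves
(a). In general $\Theta\widetilde\Theta^*-\ID=\frac{d}{dt}M_t$. By (\ref{adj}) and
Jacobi's formula, the left side of (b) equals
\[
 \int_0^1\tr\Bigl(\adj M_t\,\frac{dM_t}{dt}\Bigr)dt=\det M_1-\det M_0
 =\det\Theta\;\overline{\det\widetilde\Theta}-1 .\qedhere
\]
\end{proof}

\section{The case of equality}\label{sec:equal}

Suppose that $\Lambda_k(E)=\Lambda_k(J)$ for some $k\ge1$. Let $f_1,\dots,f_k$ be a
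maximizing system in (\ref{Fan}), and let $P$ be the projection onto its span.

\subsection{Reduction to finitely many intervals}

The function $\rho=\sum_j|f_j|^2$ is real analytic, is not identically zero, and
tends to $0$ at $\pm\infty$. Its positive level sets are therefore finite. So there
is a $c>0$ such that $E'=\{\rho>c\}$ has measure $|E|$, and $E'$ is a finite union
of bounded intervals. By (\ref{mainineq}) applied to $E'$,
\[
 0\le\int_\R(\one_{E'}-\one_E)(\rho-c)=\int_{E'}\rho-\int_E\rho
 \le\Lambda_k(J)-\Lambda_k(E)=0 .
\]
The first integrand is nonnegative, and it is positive almost everywhere on
$E\triangle E'$. Hence $E=E'$ up to a null set, and we may take $E$ to be of the
form (\ref{E}). It remains to exclude $r\ge2$.

\subsection{An invariant subspace}

Assume that $r\ge2$. The eigenvalues $\lambda_j(J)$ are simple \cite{SP}, so in
(\ref{deficit}) we can choose $\lambda_{k+1}(J)<\tau<\lambda_k(J)$. Equality then
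forces $\gamma_j=1$ for $j\le k$ and $\gamma_j=0$ for $j>k$. Since
$0\le\Gamma\le K$, this means that $\Gamma$ is the projection $P_J$ onto the span
of $\psi_1,\dots,\psi_k$. Therefore
\[
 \sum_\iota V_\iota PV_\iota^*=P_J,\qquad
 \sum_\iota V_\iota(K-P)V_\iota^*=K-P_J .
\]
All the terms are positive operators, so $(K-P_J)V_\iota P=0$ and
$P_JV_\iota(K-P)=0$. In other words, $V_\iota P=P_JV_\iota$ for every $\iota$. By
Lemma \ref{mult}(c), this applies to the first two components of $W$,
\[
 (W_0f)(w)=\sum_{\theta(x)=w}\frac{f(x)}{\theta'(x)},\qquad
 (W_1f)(w)=\sqrt{\mu_1}\sum_{\theta(x)=w}\frac{f(x)}{(x-c_1)\theta'(x)} .
\]

\begin{lemma}\label{last}
Let $(Rf)(x)=(f(x)-f(c_1))/(x-c_1)$. Then $R$ maps $\PW$ into itself and has no
eigenvector there. Moreover $W_1=\sqrt{\mu_1}\,W_0R$, and $W_0$ is injective on
$\PW$.
\end{lemma}

\begin{proof}
The formula
\[
 \frac{e^{2\pi i\xi x}-e^{2\pi i\xi c_1}}{x-c_1}
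 =2\pi i\int_0^\xi e^{2\pi i\eta x}e^{2\pi i(\xi-\eta)c_1}\,d\eta
\]
shows that $R$ preserves $\PW$. If $Rf=\nu f$, then
$(1-\nu(z-c_1))f(z)=f(c_1)$ for all complex $z$. Since $f$ is entire it must be
constant, and so $f=0$.

An off-diagonal entry of (\ref{complete}) reads
$\sum_{\theta(x)=w}1/((x-c_1)\theta'(x))=0$. This gives $W_1=\sqrt{\mu_1}\,W_0R$.

For $1\le j\le r-1$, let $x_j(w)$ be the branch of $\theta^{-1}$ that tends to
$c_j$ as $w\to\infty$. The pole at $c_j$ is simple, so $x_j$ is analytic at
$w=\infty$ and $x_j'(w)=O(w^{-2})$. If $W_0f=0$, then for large real $x$,
\[
 f(x)=-\theta'(x)\sum_{j=1}^{r-1}f\bigl(x_j(\theta(x))\bigr)\,x_j'(\theta(x)).
\]
The right side is analytic in a complex neighborhood of $\infty$ and vanishes at
$\infty$. By the identity theorem and Liouville's theorem, $f=0$.
\end{proof}

Now let $f\in\Ran P$. The intertwining relations and Lemma \ref{last} give
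\[
 \sqrt{\mu_1}\,W_0(K-P)Rf=(K-P_J)W_1f=W_1(K-P)f=0 .
\]
Since $W_0$ is injective, $Rf\in\Ran P$. So $\Ran P$ is a nonzero
finite-dimensional space invariant under $R$, and it contains an eigenvector of
$R$. This contradicts Lemma \ref{last}. Hence $r=1$, which completes the proof of
Theorem \ref{main}. \qed

\end{document}
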